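\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{{\bf Theorem}}[section]
\newtheorem{lemma}[theorem]{{\bf Lemma}}
\newtheorem{proposition}[theorem]{{\bf Proposition}}
\newtheorem{corollary}[theorem]{{\bf Corollary}}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Circle Packings on Open Surfaces]{Circle Packings on Open Surfaces
with Projective Structures and a Discrete Schoen Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be an oriented surface, possibly of infinite type, with a
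triangulation $\tau$ of bounded valence whose lift to the universal cover
satisfies a linear isoperimetric inequality. We show that every point of the
associated Teichm\"uller space underlies a projective structure carrying a
circle packing with nerve $\tau$, and that the cross ratios of the packing obey
a bound independent of the topology of $\Sigma$. In particular every
quasisymmetric homeomorphism of the circle is the boundary map of a locally
univalent circle packing with prescribed nerve. This is the circle packing
counterpart of the existence statement in the Schoen conjecture on harmonic
maps. We also show that the uniformization map from the space of bounded
packings is a covering for the Weil--Petersson topology.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected oriented surface without boundary, not necessarily
compact, and fix a triangulation $\tau$ of $\Sigma$. Loops and multiple edges
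are allowed, but the lift $\tilde\tau$ to the universal cover must be
simplicial. Round disks make sense in any projective structure on $\Sigma$, so
one can consider the pairs formed by a projective structure and a circle packing
on it with nerve $\tau$. The question is which Riemann surfaces underlie such
pairs.

For closed $\Sigma$, Kojima, Mizushima and Tan \cite{KMT1} conjectured that these
pairs are parameterized by the Teichm\"uller space. Tori were treated by
Mizushima \cite{Miz} and Lam \cite{Lam1}. In higher genus, the map to the
Teichm\"uller space was shown to be proper in \cite{KMT2} when $\tau$ has one
vertex, and by Schlenker and Yarmola \cite{SY} in general. Bonsante and Wolf
\cite{BW} proved that the pairs form a manifold of the expected dimension; see
also \cite{Sch}. All these arguments concern a fixed compact surface. For open
surfaces some hypothesis is needed: Bowers and Ruffoni \cite{BR} showed that the
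conjecture fails for certain infinite packings on punctured surfaces.

In this paper we remove compactness. Call $\tau$ \emph{$d$-bounded} if its
valences are at most $d$, and every finite set $F$ of vertices of $\tilde\tau$
is joined to its complement by at least $\#F/d$ edges. Examples are the
triangulations with all valences between $7$ and $d$, and, for suitable $d$, all
coverings of a triangulated closed surface of genus at least two. Such a $\tau$
is the nerve of a packing on a unique complete hyperbolic surface $X_0$, which we
call the \emph{Koebe packing}.

A packing on a projective surface is determined by its \emph{shears}, the
logarithms of the absolute values of cross ratios of neighboring contact points.
Let $\cC_\tau$ be the space of pairs whose shears are bounded. The surface of such
a pair is quasiconformally marked by $X_0$, so there is a uniformization map
\begin{equation*}
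    u : \cC_\tau \to \cT(X_0)
\end{equation*}
to the Teichm\"uller space of $X_0$. This space is infinite dimensional unless
$\Sigma$ is closed.

\begin{theorem}\label{thm:main}
Let $\tau$ be a $d$-bounded triangulation of $\Sigma$.
\begin{enumerate}
\item The map $u : \cC_\tau \to \cT(X_0)$ is surjective.
\item If the image of a point of $\cC_\tau$ is within Teichm\"uller distance $R$ of
$X_0$, then its shears are bounded by a constant depending only on $d$ and $R$.
\item In the $\ell^2$ topology on shears, $\cC_\tau$ is a Hilbert manifold, and
$u$ is a smooth covering of $\cT(X_0)$ with its Weil--Petersson topology. If
$\Sigma$ is a disk or is closed, $u$ maps each component of $\cC_\tau$
diffeomorphically onto a component of $\cT(X_0)$.
\end{enumerate}
\end{theorem}

Thus if the hyperbolic metric of a Riemann surface $X$ is bilipschitz to the
equilateral metric of a triangulation $\tau$, then some projective structure on
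$X$ carries a packing with nerve $\tau$. When $\Sigma$ is a disk, $\cT(X_0)$ is
the universal Teichm\"uller space, and we obtain the solution of a boundary value
problem.

\begin{corollary}\label{cor:schoen}
Consider the Koebe packing, in the unit disk $\D$, of a $d$-bounded triangulation
of the disk. Every quasisymmetric homeomorphism of $\partial\D$ has a
quasiconformal extension $F:\D\to\D$ with the following property. There is a
locally univalent meromorphic function $\delta$ on $\D$ such that $\delta\circ F$
maps each disk of the packing homeomorphically onto a round disk and is M\"obius
on each interstice. The dilatation of $F$ and the Schwarzian norm of $\delta$ are
bounded in terms of $d$ and the quasisymmetry constant.
\end{corollary}

The corresponding statement for harmonic maps is the existence part of the Schoen
conjecture, proved by Markovic \cite{Mar}; see also Benoist and Hulin \cite{BH}.
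Lam \cite{Lam2} recently associated circle homeomorphisms of Weil--Petersson class
with finite energy deformations of infinite circle patterns. Part (3) shows that
every homeomorphism of that class comes from exactly one packing in the component
of the Koebe packing.

We do not prove that $u$ is injective: different components of $\cC_\tau$ might
have the same image. For closed $\Sigma$, the theorem gives the conjecture of
\cite{KMT1} whenever $\cC_\tau$ is connected, as it is for the one-vertex
triangulations of \cite{KMT2}.

The main point is the estimate (2). As in \cite{Mar,BH}, we examine a point where
the map under study is nearly farthest from a reference map. Those papers then use
subharmonicity of distance functions, for which we know no analogue here. We use
an isoperimetric inequality instead. It holds because the leaves of a horocyclic
foliation are quasigeodesics of $\tilde\tau$ wherever the packing degenerates.

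The plan is as follows. We collect known facts in \S 2 and describe $\cC_\tau$ in
\S 3. The estimate (2) is proved in \S 4. In \S 5 we show that one Hermitian form
is negative on changes of the projective structure and positive on motions of the
contact points. From this we deduce in \S 6 that $u$ is a local diffeomorphism, and
\S 7 completes the proof.

\section{Preliminaries}

We write $\cC=\cC_\tau$ and $\cT=\cT(X_0)$. The letters $C$ and $c$ denote positive
constants which may change from line to line. We use the following known facts.

\begin{itemize}
\item \emph{The Koebe packing.} By the discrete Cheeger inequality, a finitely
supported function $\phi$ on the vertices of $\tilde\tau$ has Dirichlet energy at
least $c\sum\phi^2$. So $\tilde\tau$ is transient. By \cite{HS,BS} it is the nerve
of a locally finite packing of $\Hyp$, unique up to isometry, and this descends to
$X_0$.

The radii are bounded above and below in terms of $d$. The upper bound holds
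because at most $d$ circles surround each circle. For the lower bound, center a
circle at $0\in\D$ and suppose that its euclidean radius $r$ is small. Evaluate
$\log(2|z|)/\log(2r)$, truncated to $[0,1]$, at the centers. By the ring lemma
\cite{RS} its energy is at most $C/|\log r|$, while it is at least $c$.

\item \emph{The Teichm\"uller space.} A point of $\cT$ is a class of quasiconformal
maps $X_0\to X$, two maps being equivalent if their normalized lifts to $\D$ have
the same boundary values. A $K$-quasiconformal homeomorphism of $\D$ is a
quasi-isometry of the hyperbolic metric and is uniformly continuous in that metric,
with bounds depending only on $K$.

\item \emph{The Weil--Petersson topology} \cite{Cui,TT,Yan}. Each $X\in\cT$ has
injectivity radius bounded below. Hence the Hilbert space $Q(X)$ of holomorphic
quadratic differentials which are square integrable in the hyperbolic metric embeds
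continuously in the space of bounded ones. Restricting the Bers charts at all base
points to square integrable differentials makes $\cT$ a Hilbert manifold, in
general disconnected. For $\|\mu\|_\infty<1/2$ the Bers map at $X$ satisfies
$\|\beta(\mu)\|_2\le C\|\mu\|_2$, so it is holomorphic near $0$ on
$L^\infty\cap L^2$. Up to a constant factor, $d\beta_0(\mu)$ represents the
functional $q\mapsto\int_X\mu q$ on $Q(X)$. If $\Sigma$ is a disk, each component of
$\cT$ is homeomorphic to a Hilbert space \cite{ST}.

\item \emph{The Bochner formula.} Let $w$ be a holomorphic vector field and
$e^{\varphi}|dz|$ a metric of curvature $k$. Put $\nabla w=w_z+2\varphi_z w$ and
$\Theta(w)=\frac12\Im(e^{2\varphi}\,\overline{w}\,\nabla w\,dz)$. Then
\begin{equation}\label{eq:bochner}
    d\Theta(w)=\bigl(|\nabla w|^2-\tfrac{k}{2}|w|^2\bigr)\,dA,
\end{equation}
where $|w|$ is measured in the metric. The same computation shows that compactly
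supported vector fields $W$ on a hyperbolic surface satisfy
\begin{equation}\label{eq:dbar}
    \|W\|_2^2\le 2\,\|\bar\partial W\|_2^2 .
\end{equation}
Thus $\bar\partial$ has closed range: a Beltrami differential in $L^2$ which
annihilates $Q(X)$ is $\bar\partial$ of a vector field in $L^2$.

\item \emph{Quasigeodesics} \cite[Chapter 3]{CDP}. A quasigeodesic in $\Hyp$ stays
within bounded distance of a geodesic. Given $C$, there is $m$ such that a sequence
of points is a quasigeodesic, with constants depending only on $C$, provided that
every $m$ consecutive terms form a $(C,C)$-quasigeodesic.
\end{itemize}

\section{The Shear Parameter Space $\cC$}

Let $S$ be a projective surface with a packing with nerve $\tau$, and $V$ the set of
contact points. In the hyperbolic metric of each disk, join consecutive contact
points by geodesics. This cuts the disk into an ideal polygon and lunes of angle
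$\pi/2$. Cut the polygons into ideal triangles by \emph{diagonals}, in a
combinatorial pattern fixed once and for all. An interstice and its three lunes form
a round disk, in whose hyperbolic metric the interstice is an ideal triangle. We call
all these ideal triangles and lunes \emph{cells}.

A \emph{side} is an arc of a packing circle between consecutive contact points. The
sides and diagonals form the edge set $E$ of a triangulation $\Delta$ with vertex set
$V$ and valence at most $2d$. Its faces correspond to the ideal triangles. Put
$\theta(e)=\pi/2$ for a side and $\theta(e)=0$ for a diagonal. Develop an edge $e$ so
that it runs from $0$ to $\infty$, and let $a$ and $b$ be the opposite vertices on its
left and right. The \emph{shear} $s(e)\in\mathbb{R}$ is defined by
\begin{equation}\label{eq:shear}
    -a/b=\exp\bigl(s(e)+i\theta(e)\bigr).
\end{equation}

Conversely, any $s:E\to\mathbb{R}$ prescribes a gluing of cells. Place a vertex $p$ at
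$\infty$. Its neighbors are then the vertices of a polygonal path with four right
angles, and the holonomy $h_p(s)$ around $p$ has the form $z\mapsto\alpha z+\gamma$ with
$\alpha>0$. Suppose that
\begin{equation}\label{eq:closing}
    h_p(s)=\mathrm{id}\qquad\text{for all } p\in V.
\end{equation}
Then each path closes up to a rectangle, and the cells at $p$ fill a punctured
neighborhood of $\infty$. So the projective structure extends over $V$, and the polygons
with their lunes are the disks of a packing on a projective surface $S_s$. Hence
\begin{equation*}
    \cC=\{\,s\in\ell^\infty(E;\mathbb{R}) \mid s \text{ satisfies } \eqref{eq:closing}\,\}.
\end{equation*}
The $\ell^2$ topology is defined by the distance $\|s-s'\|_2\in[0,\infty]$. The moduli of
the rectangles are the cross ratio parameters of \cite{KMT1,KMT2}.

We next define a marking $F_s:X_0\to S_s$. On each interstice it is the M\"obius map which
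matches the vertices. Identify each disk, in both surfaces, with $\D$ by sending three
chosen contact points to the cube roots of unity. On its boundary we already have a
piecewise M\"obius homeomorphism $e^{it}\mapsto e^{i\phi(t)}$, and we extend it by
$re^{it}\mapsto re^{i\phi(t)}$. The Beltrami coefficient in that disk is
\begin{equation}\label{eq:mu}
    e^{2it}\,\frac{1-\phi'(t)}{1+\phi'(t)} .
\end{equation}
It depends only on the shears of the sides and diagonals of the disk, and it does so
smoothly in the sup norm, whether or not \eqref{eq:closing} holds. For $s\in\cC$ the map
$F_s$ is therefore quasiconformal, and we set $u(s)=[F_s]$.

\begin{lemma}\label{lem:geometry}
For $s\in\cC$, the marking $F_s$ is $C$-bilipschitz in the hyperbolic metrics and the
Schwarzian norm of $S_s$ is at most $C$, where $C$ depends only on $d$ and
$\|s\|_\infty$.
\end{lemma}

\begin{proof}
The configurations of cells meeting a given closed cell range over a compact family. So each
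point of $\tS_s$ is the center of a projective chart onto $\D$ in which $F_s$ is uniformly
bilipschitz. Identify $\tS_s$ conformally with $\D$. The inverse of the chart is a univalent
map $\psi:\D\to\D$, and we may assume $\psi(0)=0$. As $F_s^{-1}$ is uniformly quasiconformal,
hence uniformly continuous, $\psi(\frac12\D)$ has diameter at least $c$. The Schwarz lemma and
the Koebe distortion theorem give $c\le|\psi'(0)|\le1$ and bound the higher derivatives of
$\psi$ at $0$. Both claims follow.
\end{proof}

\section{Preimages of Bounded Sets are Bounded}

The aim of this section is

\begin{proposition}\label{prop:bound}
If $s\in\cC$ and $u(s)$ is represented by a $K$-quasiconformal map, then
$\|s\|_\infty\le C(d,K)$.
\end{proposition}

Let $\tS$ be the universal cover of $S_s$, and $f:\tS\to\Hyp$ a lift of $F_s^{-1}$. Until the
proof of the proposition, constants depend on $d$ only, and not on $s$. The $f$-image of each
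cell has diameter at most $C$, and $f$ restricts to a uniform quasi-isometry from the vertex set
of $\tilde\Delta$, with the graph metric, to $\Hyp$.

We use Thurston's metric (see \cite{KT}) for the surface punctured at $V$. It is the hyperbolic
metric on each ideal triangle. On a lune with vertices $0,\infty$ it is $|dz/z|$, so that the
lune is a flat strip $\mathbb{R}\times[0,\pi/2]$.

In an ideal triangle, three mutually tangent horocyclic arcs of length $1$ cut off three spikes.
Foliate the spikes by horocyclic arcs and the strips by perpendicular segments. These join up to
$C^1$ curves, the \emph{leaves}. Arc length along the edges is an invariant transverse measure. In
the coordinate of \eqref{eq:shear}, the horocyclic arcs of length $1$ on the two sides of $e$ lead
to the points of $e$ of modulus $|a|$ and $|b|$. We call these the \emph{feet} on $e$. They are
$|s(e)|$ apart.

The shears at $p$ sum to zero by \eqref{eq:closing}. So the leaves which go around $p$ through the
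spikes at $p$ are closed. We call them \emph{peripheral}. They fill a half-infinite cylinder, and
the cylinders of different vertices have disjoint interiors. Let $N_p$ consist of $p$ and the
peripheral leaves at distance more than $1$ from the boundary of its cylinder. Define a conformal
metric $\varrho$ on $\tS$ to be zero on each $N_p$ and Thurston's metric elsewhere. Below, $\length$
and $\area$ refer to $\varrho$.

A path of length at most $1$ meets at most one $N_p$, and outside $N_p$ it cannot cross a lune. Hence
every path $\gamma$ satisfies
\begin{equation}\label{eq:lipschitz}
    \operatorname{diam} f(\gamma)\le C\,(1+\length\gamma).
\end{equation}

Say that a segment of a non-peripheral leaf is \emph{$w$-wide} if it meets each edge at distance at
least $w$ from both feet.

\begin{lemma}\label{lem:wide}
There is $w=w(d)$ such that $f$ maps the successive points where a $w$-wide segment meets the edges
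to a quasigeodesic, with constants depending only on $d$.
\end{lemma}

\begin{proof}
Fix $m$, and let $\gamma$ be a $w$-wide segment which begins and ends on edges and meets edges
$n\le m$ times. We show that if $w$ is large in terms of $m$, then the $f$-images of the ends of
$\gamma$ are at least $n/C-C$ apart, with $C$ independent of $m$. This suffices, by the last item of
\S 2.

Develop $\gamma$ so that it starts at $1$ on an edge from $0$ to $\infty$. The third vertex $a$ of the
next triangle satisfies $|a|\le e^{-w}$ or $|a|\ge e^{w}$. In the first case $\gamma$ crosses the
triangle along a straight segment of euclidean length $|a|$ and goes on to the edge from $a$ to $\infty$.
The second case is symmetric under $z\mapsto1/z$. Repeat this at most $m$ times. We find that, uniformly
as $w\to\infty$, the edges met by $\gamma$ converge to rays from $0$ to $\infty$, and the arcs of $\gamma$
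in lunes converge to successive quarters of the unit circle. The arcs in triangles have length and total
curvature tending to zero.

Suppose that a subsegment of $\gamma$ crossing $k$ lunes forms a Jordan curve with a path $\alpha$ along
edges. This curve bounds a disk in $\tS$. Pull back to it a round metric of the sphere in which the unit
circle has total geodesic curvature $3\pi/2$ towards the side where the disk lies. By the Gauss--Bonnet
formula,
\begin{equation}\label{eq:gb}
    \tfrac{3\pi}{8}\,k\le 2\pi-\kappa(\alpha)+o(1),
\end{equation}
where $\kappa(\alpha)$ is the total turning of $\alpha$, including the corners at its ends. If $\alpha$
consists of $r$ circular arcs, then $|\kappa(\alpha)|\le4\pi r$.

\medskip
\noindent{\bf Claim:} For large $w$, the segment $\gamma$ meets no edge twice.
\medskip

\noindent{\it Proof of Claim.}
Otherwise take a minimal subsegment with both ends on one edge, and let $\alpha$ be the piece of that edge
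between them. Both ends are close to the unit circle and both crossings have the same direction. So $\alpha$
is short, its two right angles cancel, and $k$ is a multiple of $4$. Also $k>0$, because a diagonal separates
its polygon. Now \eqref{eq:gb} gives $k=4$.

The resulting closed curve crosses four distinct sides. It therefore passes through two disks and two
interstices, each interstice being adjacent to both disks. Since $\tilde\tau$ is simplicial, these are the
disks and interstices at one contact point $p$. All the edges crossed then end at $p$, so the leaf is
peripheral. This is a contradiction.
\qed
\medskip

Now join the ends of $\gamma$ by a simple path along $r$ edges or pieces of edges, where $r$ is at most $C$
times one plus the distance between the $f$-images of the ends. By the claim, this path meets $\gamma$ at most
$r$ times. Cut it at these points. Each piece forms a Jordan curve with a subsegment of $\gamma$, and these
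subsegments cover $\gamma$. Summing \eqref{eq:gb}, we see that $\gamma$ crosses at most $Cr$ lunes. It crosses
fewer than $d$ diagonals in a row, so $n\le Cr$.
\end{proof}

Fix this $w$. The next lemma replaces the maximum principle.

\begin{lemma}\label{lem:iso}
There are constants $C_0$ and $C$ with the following property. Let $Z\subset\Hyp$ be a closed half-plane or a
point, and put $h=\dist(f(\cdot),Z)$. Let $U\subset\tS$ be a relatively compact Jordan domain with piecewise
smooth boundary, on which $h\le M$, where $M\ge1$. If $Z$ is a half-plane and $t\ge0$, then
\begin{equation}\label{eq:iso}
    \area\bigl(U\cap\{h>t+C_0\}\bigr)\le CM\bigl(1+\length(\partial U\cap\{h>t\})\bigr).
\end{equation}
If $Z$ is a point, then $\area U\le CM(1+\length\partial U)$.
\end{lemma}

\begin{proof}
Let $Z$ be a half-plane. Put $\Lambda=1+\length(\partial U\cap\{h>t\})$ and $d_Z=\dist(\cdot,Z)$. We choose large
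constants $C_1<C_2<C_3<C_0$ in turn.

We first count cells. Cut $\partial U$ into arcs of length $1$ and at most one shorter arc. By
\eqref{eq:lipschitz}, the arcs which meet $\{h>t+C_1\}$ lie in $\{h>t\}$, so there are at most $\Lambda$ of them.
Realize $\tilde\tau$ in $\Hyp$ by joining the centers of the Koebe packing, and let $U'$ be the union of its
triangles which meet $f(U)$. Each edge of $\partial U'$ is within bounded distance of $f(\partial U)$. Hence
$\partial U'\cap\{d_Z>t+C_2\}$ has hyperbolic length at most $C\Lambda$.

Apply the divergence theorem to the gradient of $d_Z$ on $U'\cap\{d_Z>t+C_2\}$. The divergence is
$\tanh d_Z\ge1/2$, and the outward flux through the level set is negative or zero. So this region has hyperbolic area
at most $C\Lambda$. It follows that
\begin{equation}\label{eq:count}
    \text{at most $C\Lambda$ cells meet } U\cap\{h>t+C_3\}.
\end{equation}

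An ideal triangle has area $\pi$. In a lune, the peripheral leaves and the leaves passing within $w$ of a foot fill
area at most $C$. By \eqref{eq:count}, these parts contribute at most $C\Lambda$ to the left side of \eqref{eq:iso}.

Let $x$ be any other point of $U\cap\{h>t+C_0\}$. It lies on a maximal $w$-wide segment, whose $f$-image follows a
geodesic by Lemma \ref{lem:wide}. Along a geodesic outside $Z$, the function $y=\sinh d_Z$ satisfies $y''=y$, so in at
least one direction $y(r)\ge y(0)\cosh r$. Follow the leaf from $x$ in that direction, and stop on reaching $\partial U$
or a point of an edge within $w$ of a foot. Up to that point $h>t+C_3$. Since $h\le M$ on $U$, we stop after crossing at
most $CM$ lunes.

The possible stopping points have transverse measure at most $\Lambda$ on $\partial U$, and at most $C\Lambda$ near the
feet by \eqref{eq:count}. The transverse measure is invariant, and area in a lune is its product with length along the
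leaves. So the points $x$ fill area at most $CM\Lambda$. This proves \eqref{eq:iso}.

If $Z$ is a point, the same proof applies with no restriction on levels. The divergence is now $\coth d_Z\ge1$, and a
quasigeodesic leaves a ball of radius $M$ within $CM$ steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
Constants now depend on $d$ and $K$. Identify $\tS$ conformally with $\D$, and write $B(x,r)$ for hyperbolic balls in it.
There is a $K$-quasiconformal map $f_0:\D\to\Hyp$ with the same boundary values as $f$. Put
\begin{equation*}
    D=\sup_x\,\dist\bigl(f(x),f_0(x)\bigr),\qquad N^2=\sup_x\,\area B(x,1).
\end{equation*}
Both are finite, because $s$ is bounded and so $f$ is a quasi-isometry.

The ball $B(x,2)$ has area at most $CN^2$. By the Cauchy--Schwarz inequality, some circle about $x$ of radius between $1$ and
$2$ has length at most $CN$. Lemma \ref{lem:iso} with $Z=\{f_0(x)\}$ gives $N^2\le C(D+1)(N+1)$, whence
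\begin{equation}\label{eq:N}
    N\le C(D+1).
\end{equation}

We claim that $D\le C$. Suppose that $D$ is large, and normalize so that $f(0)$ and $f_0(0)$ are at least $D-1$ apart. Let $Z$ be
the half-plane of points at least as close to $f_0(0)$ as to $f(0)$, and let $h=\dist(f(\cdot),Z)$. Then $h(0)\ge(D-1)/2$.

The set $G=f_0^{-1}(\Hyp\setminus Z)$ is uniformly quasiconvex and at distance at least $cD$ from $0$. So there are
$\zeta\in\partial\D$ and an integer $n$ with $cD\le n\le D$ such that
\begin{equation*}
    G\subset\{\,|z-\zeta|<e^{-n-1}\}.
\end{equation*}
For $0\le r\le n$, put $U_r=\{z\in\D:|z-\zeta|>e^{-r}\}$. On $U_n$ we have $f_0\in Z$, so $h\le D$. A point with $h>0$ is within
hyperbolic distance $CD$ of $G$. If it lies in $U_n$, then its euclidean distance from $G$ is at least $ce^{-n}$, and therefore
$1-|z|\ge e^{-CD}$. Thus
\begin{equation}\label{eq:support}
    U_n\cap\{h>0\}\subset B(0,CD).
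\end{equation}

For $t\ge0$, let $A(r,t)$ be the area of $U_r\cap\{h>t\}$, and $l(r,t)$ the length of the part of the arc $|z-\zeta|=e^{-r}$ where
$h>t$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lengtharea}
    \int_0^{r}l(r',t)^2\,dr'\le\pi A(r,t).
\end{equation}
For $r\geq 1$, choose $r'\in[r-1,r]$ with $l(r',t)^2\le\pi A(r,t)$, and apply Lemma \ref{lem:iso} to the intersection of $U_{r'}$ with
a very large ball about $0$. By \eqref{eq:support}, the boundary of the ball contributes nothing. We obtain
\begin{equation*}
    A(r-1,\,t+C_0)\le CD\bigl(1+\sqrt{A(r,t)}\,\bigr).
\end{equation*}
With this constant $C$, the numbers $a_k=\max\{1,A(n-k,kC_0)\}/(2CD)^2$ satisfy $a_{k+1}\le\sqrt{a_k}$. By \eqref{eq:N} and
\eqref{eq:support}, $\log a_0$ is at most a constant times $D$. So for $k=\lceil\log_2D\rceil$,
\begin{equation}\label{eq:upper}
    A(n-k,\,kC_0)\le CD^2 .
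\end{equation}

On the other hand, take the geodesic ray from $f(0)$ pointing directly away from $Z$. Its preimage under $f$ runs from $0$ to a point of
$\partial\D$ in the closure of $G$, and $h\ge(D-1)/2$ along it. So each arc $|z-\zeta|=e^{-r}$, $0\le r\le n$, contains a point with
$h\ge(D-1)/2$, while $h=0$ near its ends. By \eqref{eq:lipschitz}, $l(r,kC_0)\ge cD$. Then \eqref{eq:lengtharea} gives
$A(n-k,kC_0)\ge cD^3$. For large $D$ this contradicts \eqref{eq:upper}, and the claim follows.

Consequently $f$ is a quasi-isometry with uniform constants, and $N\le C$ by \eqref{eq:N}. Every lune then has bounded diameter in $\D$,
hence bounded area. So the part of each side outside the sets $N_p$ has bounded length. The part of each polygon outside these sets now has
bounded perimeter, which bounds the corresponding part of each diagonal. The two feet on an edge $e$ lie outside the sets $N_p$, so
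$|s(e)|\le C$.
\end{proof}

\section{A Hermitian Form is Definite on Two Subspaces}

Fix $s\in\cC$ and put $S=S_s$. In this section and the next, constants depend on $d$ and $\|s\|_\infty$. Norms refer to the hyperbolic metric
of $S$ unless stated otherwise. By Lemma \ref{lem:geometry}, estimates in projective charts near a cell are uniform over the cells.

A \emph{M\"obius field} is a vector field which is a polynomial of degree at most two in projective charts. To an oriented edge $e$ from $p$ to
$p'$ we attach the M\"obius field
\begin{equation*}
    \xi_e=\frac{(z-p)(z-p')}{p-p'}\,\frac{\partial}{\partial z}.
\end{equation*}
Let $j$ assign to each $p\in V$ a $1$-jet of a holomorphic vector field, and let $q\in Q(S)$. Define functions on $E$ by
\begin{equation*}
    Lj(e)=\frac{j'(p)+j'(p')}{2}-\frac{j(p)-j(p')}{p-p'},\qquad
    Iq(e)=\frac12\int_e\xi_e\,q .
\end{equation*}
They do not depend on the chart or on the orientation of $e$. With the norm $\|j\|^2=\sum_p(|j(p)|^2+|\nabla j(p)|^2)$, both $L$ and $I$ are bounded
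operators into $\ell^2(E;\mathbb{C})$. For a holomorphic vector field $v$, integration by parts gives
\begin{equation}\label{eq:LI}
    Lv=I(v''').
\end{equation}
In particular $L$ kills M\"obius fields.

For $\ell\in\ell^2(E;\mathbb{C})$, write $\ell_1,\ell_2,\ell_3$ for its values on the edges of a face in counterclockwise order. Define a skew form
$\omega$, a real operator $B$ and a Hermitian form $H$ by
\begin{gather*}
    \omega(\ell,\ell')=\sum_{\text{faces}}\ \sum_{i\bmod 3}(\ell_i\ell'_{i+1}-\ell_{i+1}\ell'_i)=\sum_e\ell(e)\,B\ell'(e),\\
    H(\ell)=\omega(\Re\ell,\Im\ell)=\sum_{\text{faces}}\ \sum_{i\bmod 3}\Im(\overline{\ell_i}\,\ell_{i+1})
    =\frac12\sum_e\Im\bigl(\overline{\ell(e)}\,B\ell(e)\bigr).
\end{gather*}
Thus $B\ell(e)$ is the alternating sum of $\ell$ over the quadrilateral around $e$. In $BLj(e)$ the derivatives $j'$ cancel. What remains is the variation
of the logarithm of the cross ratio \eqref{eq:shear} when the vertices move with velocities $j(p)$. Equivalently, let $m_t$ be the M\"obius field with the same
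values as $j$ at the vertices of a face $t$. If $t$ and $t'$ are the faces on the left and right of $e$, then
\begin{equation}\label{eq:jump}
    m_t-m_{t'}=BLj(e)\,\xi_e .
\end{equation}

For $\sigma\in\ell^2(E;\mathbb{C})$, let $\eta_p(\sigma)=\sum\sigma(e)\xi_e$, summed over the edges leaving $p$. Since $\xi_e'(p)=1$ and $\xi_e''=2/(p-p')$,
\begin{equation}\label{eq:transpose}
    \sum_e\sigma(e)\,Lj(e)=\frac12\sum_p\bigl(\eta_p'\,j'-\eta_p''\,j\bigr)(p).
\end{equation}
If $\sigma=BIq$, solve $v'''=q$ on $\tS$. By \eqref{eq:LI} and \eqref{eq:jump}, the sum $\eta_p(\sigma)$ telescopes to zero. Hence
\begin{equation}\label{eq:orthogonal}
    \omega(Lj,Iq)=0 .
\end{equation}

\begin{lemma}\label{lem:negative}
$H(Iq)\le-c\,\|q\|_2^2$ for all $q\in Q(S)$.
\end{lemma}

\noindent{\it Remark.} The integration by parts in Thurston's metric is in the spirit of Scannell and Wolf \cite{SW}.

\begin{proof}
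Solve $v'''=q$ on $\tS$, and let $m_t$ interpolate $v$ at the vertices of $t$. On the ideal triangle $t$ put $w=w_t=v-m_t$. Orient the edges, and on each lune
let $w$ be the field of the triangle on its right. These fields descend to $S$. We integrate \eqref{eq:bochner} over the cells, in Thurston's metric.

Near an edge $e$ from $p=0$ to $p'=\infty$, use the coordinate $\zeta=\log z$. Along the adjacent cell boundaries the metric is $|d\zeta|$ to first order, so
$\Theta(w)=\frac12\Im(\overline{w}\,dw)$ there. Since $w$ vanishes at $p$ and $p'$, in this coordinate it converges exponentially to $w'(p)$ at one end and to
$-w'(p')$ at the other. So the ends of the cells give no boundary terms, and $\int_e dw=-2Iq(e)$ by \eqref{eq:LI}. By \eqref{eq:jump}, the difference
$w_t-w_{t'}$ is the constant $-BIq(e)$. The boundary terms along $e$ therefore add up to $\Im\bigl(\overline{BIq(e)}\,Iq(e)\bigr)$. Summing over $e$, we get, in
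Thurston's metric,
\begin{equation*}
    -2H(Iq)=\sum_{\text{triangles}}\int\bigl(|\nabla w|^2+\tfrac12|w|^2\bigr)\,dA+\sum_{\text{lunes}}\int|\nabla w|^2\,dA .
\end{equation*}

We have $q=w'''$ in each cell, and in a lune this reads $q=(w_{\zeta\zeta\zeta}-w_\zeta)\,d\zeta^2$. By the Cauchy estimates, the right side above is at least
$c(\varepsilon)\int|q|^2$, the integral being over the complement of the $\varepsilon$-neighborhood of the cell boundaries. That neighborhood has area at most
$C\varepsilon$ in each unit ball. By the mean value inequality it carries at most $C\varepsilon\|q\|_2^2$. It remains to take $\varepsilon$ small.
\end{proof}

\begin{lemma}\label{lem:positive}
$H(Lj)\ge c\sum_p|j(p)|^2$ whenever $\|j\|<\infty$.
\end{lemma}

\noindent{\it Remark.} For finitely many points in the plane, this form is essentially the K\"ahler form of David and Eynard \cite{DE}. Its decomposition into
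contributions of ideal tetrahedra follows the pattern of \cite{NZ}. A related vanishing theorem for closed surfaces is proved by another method in \cite{BW}.

\begin{proof}
We may assume that $j$ has finite support. We shall remove vertices, and see that $H$ decreases to zero.

Call a triangulation of $S$ \emph{Delaunay} if its lift has two properties. First, each face is inscribed, with its orientation, in a closed round disk of $\tS$ with
no vertex in the interior. Second, when a vertex is placed at $\infty$, its neighbors go once clockwise around a convex polygon, its \emph{link}. Straight angles are
allowed. The triangulation $\Delta$ is Delaunay, with rectangular links. The number $H(Lj)$ makes sense for every Delaunay triangulation whose vertices lie in $V$.

\medskip
\noindent{\it Removing a vertex.}
Let $p$ be a vertex at which there is no loop. Place it at $\infty$, and let $\Pi$ be its link. The disks of the faces at $p$ develop to the half-planes outside the sides
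of $\Pi$. They share the point $p$, and their images have connected pairwise intersections. So their union develops injectively onto the complement of the interior of $\Pi$.

Triangulate $\Pi$ as follows. Cut off the vertices with straight angles by degenerate triangles, which are inscribed in the old half-planes. In the remaining polygon take a
farthest point triangulation, that is, one whose circumcircles all enclose $\Pi$. The exteriors of these circles are round disks of $\tS$, with no vertex but $p$ in the
interior. Replace the star of $p$ by these triangles.

Now place a neighbor $p'$ of $p$ at $\infty$, and let $a,p,b$ be consecutive in its link. The other neighbors of $p$ lie in the closed angle $apb$, and the new faces at $p'$
follow the part of their convex hull visible from $p$. So the corner $apb$ is replaced by a convex path in the triangle $apb$. The new link is convex and lies in the old one.
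It does not collapse to a segment, for then two complementary disks would form a sphere in $\tS$. Thus the new triangulation is Delaunay.

The term of $H$ attached to a triangle changes sign with its orientation. So the decrease of $H(Lj)$ is a sum, over the new faces $t$, of the value of $H(Lj)$ on the boundary of
the tetrahedron spanned by $p$ and $t$. This value does not change if we subtract $m_t$ from $j$ or alter the derivatives $j'$. So we may assume that the jets vanish at the
vertices of $t$. With $p=\infty$ we then have $Lj(pa)=\lambda a+\mathrm{const}$, where $|\lambda|$ is the size of $j(p)-m_t(p)$ in the chart $1/z$. As $t$ is oriented clockwise,
the decrease is
\begin{equation}\label{eq:drop}
    2\sum_t|j(p)-m_t(p)|^2\cdot(\text{euclidean area of }t)\ \ge\ 0 .
\end{equation}

\medskip
\noindent{\it The form is nonnegative.}
Start from any Delaunay triangulation of $S$ or of a finite cover, and from a finite set $Y$ of vertices containing the support of $j$. Since $\pi_1(S)$ is residually finite, there
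is a finite cover with no loops at the preimage of $Y$. In this cover, remove a largest set of pairwise non-adjacent vertices of the preimage. Let $Y$ now be what is left of the
preimage, and repeat. We divide all counts, and $H$, by the degree of the cover. By \eqref{eq:drop}, $H$ does not increase.

Let $n=\#Y$. The number of faces incident to $Y$ does not increase, so the sum of the valences in $Y$ stays below a constant $n_0$. By Tur\'an's theorem, each round removes at least
$n^2/(n+n_0)$ vertices. Hence $n\to0$.

At a stage with no loops at $Y$, write $Lj=\sum_{p\in Y}\ell_p$, where $\ell_p$ is the contribution of the jet at $p$. With $p=\infty$, the value $\ell_p(pa)$ is an affine function of
$a$. The link of $p$ is convex and lies in its initial link. So $|\ell_p|$, and the total variation of $\ell_p$ around the link, are bounded by a number $A$ independent of the stage.
Then $\|Lj\|_\infty\le2A$ and $\|B\ell_p\|_1\le3A$, so that $|H(Lj)|\le3A^2n\to0$. The initial value of $H(Lj)$ was therefore nonnegative.

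\medskip
\noindent{\it The lower bound.}
Return to $\Delta$, and let $T_p,T'_p$ be the two interstices at $p$. Their other four vertices are the corners of the link of $p$. When $p$ is removed, the two halves $t_1,t_2$ of this
rectangle are new faces. The fields $m_{t_1}$ and $m_{t_2}$ agree at two corners, and \eqref{eq:drop} controls their differences from $j$ at $p$. So it controls $j-m_{t_1}$ at all five
points, and it is at least $c\,|m_{T_p}-m_{T'_p}|^2$. Here M\"obius fields are measured by their supremum over a unit ball at the place in question.

Only finitely many $p$ have $m_{T_p}\ne m_{T'_p}$. In a finite cover with no loops at these vertices, they split into $2d+1$ sets of pairwise non-adjacent vertices. Remove one of these sets
and apply the previous step to what remains. Adding the resulting inequalities gives
\begin{equation*}
    H(Lj)\ge c\sum_p|m_{T_p}-m_{T'_p}|^2 .
\end{equation*}
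Finally, take an equivariant partition of unity $\{\chi_T\}$ on $\tS$, indexed by the interstices. Choose it with supports of bounded diameter and bounded gradients, and with $\chi_T=1$ on a ball
of fixed radius in $T$. The field $W=\sum\chi_Tm_T$ descends to $S$ with compact support. Nearby interstices are joined by chains of boundedly many contact points, so $\|\bar\partial W\|_2^2$ is at
most $C$ times the last sum. Also $\sum|j(p)|^2\le C\sum|m_T|^2\le C\|W\|_2^2$. Now apply \eqref{eq:dbar}.
\end{proof}

\section{$u$ is a Local Diffeomorphism}

Let $\mathfrak{b}$ be the real Hilbert space of square summable families $(\eta_p)$, where $\eta_p$ is a M\"obius field vanishing at $p$ with real derivative there. Define
\begin{equation*}
    \mathcal{A}:\ell^2(E;\mathbb{R})\to\mathfrak{b}\oplus Q(S)^*,\qquad
    \mathcal{A}\sigma=\Bigl(\bigl(\eta_p(\sigma)\bigr),\ q\mapsto\sum_e\sigma(e)\,Iq(e)\Bigr).
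\end{equation*}

We first interpret the two components. Changing the shear of $e$ at the rate $\sigma(e)$ moves one side of $e$ relative to the other by $\sigma(e)\xi_e$. So $\eta_p(\sigma)$ is the derivative of
$h_p$ in the direction $\sigma$.

Suppose that all $\eta_p(\sigma)$ vanish. Then there are M\"obius fields $m_t$, indexed by the faces of $\tilde\Delta$, with $m_t-m_{t'}=\sigma(e)\xi_e$ across each edge. They are the velocities of the
developed triangles. Let $W$ be the velocity of the developed marking. It is a locally Lipschitz vector field on $\tS$, and $\dot\mu=\bar\partial W$ is the derivative at $\varepsilon=0$ of the Beltrami
coefficient of $F_{s+\varepsilon\sigma}\circ F_s^{-1}$. The fields $W-m_t$ are equivariant, and near $t$ they are bounded by the nearby values of $\sigma$. For $q\in Q(S)$, Stokes' theorem on the faces of
$\Delta$ gives
\begin{equation}\label{eq:KS}
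    \int_S\dot\mu\,q=\frac1{2i}\sum_t\int_{\partial t}(W-m_t)\,q=i\sum_e\sigma(e)\,Iq(e),
\end{equation}
all sums converging absolutely.

\begin{lemma}\label{lem:A}
$\mathcal{A}$ is an isomorphism, and $\|\mathcal{A}^{-1}\|\le C$.
\end{lemma}

\begin{proof}
Write $Lj=a_1+ib_1$ and $Iq=a_2+ib_2$ with $a_k,b_k$ real. The imaginary part of \eqref{eq:orthogonal} says that $\omega(a_1,b_2)=\omega(a_2,b_1)$. With Lemmas \ref{lem:negative} and \ref{lem:positive}, this gives
\begin{equation}\label{eq:key}
\begin{split}
    \omega(a_1+a_2,\,b_1-b_2)&=\omega(a_1-a_2,\,b_1+b_2)\\
    &=H(Lj)-H(Iq)\ \ge\ c\Bigl(\sum_p|j(p)|^2+\|q\|_2^2\Bigr).
\end{split}
\end{equation}

By \eqref{eq:transpose}, we may identify $\mathfrak{b}^*$ with the space of those $j$ for which every $\nabla j(p)$ is real, and then $\mathcal{A}^*(j,q)=a_1+a_2$. For such $j$, the function $b_1$ depends only on the values
$j(p)$. So \eqref{eq:key} bounds $\sum|j(p)|^2+\|q\|_2^2$ by $C\|a_1+a_2\|_2^2$. The same bound then holds for the sum over the edges of $|\nabla j(p)+\nabla j(p')|^2$. Every vertex lies on a triangle, so it holds for
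$\sum|\nabla j(p)|^2$ as well. Thus $\mathcal{A}^*$ is bounded below by $c$, and $\mathcal{A}$ is surjective. It remains to prove injectivity.

Let $\mathcal{A}\sigma=0$. By \eqref{eq:KS} and \eqref{eq:dbar}, we have $\dot\mu=\bar\partial W_0$ for a vector field $W_0\in L^2(S)$. Then $v=W-W_0$ is holomorphic on $\tS$. The fields $v-m_t$ are equivariant, and their
$L^2$ norms near $t$ are square summable over the faces of $\Delta$. So $q=v'''$ belongs to $Q(S)$. For each $p\in V$ choose a face $t$ at $p$, and let $j$ be the jet of $m_t-v$ at $p$. Then $\|j\|<\infty$. The value $m_t(p)$
does not depend on the choice of $t$, so \eqref{eq:LI} and \eqref{eq:jump} give
\begin{equation*}
    \sigma=B(Lj+Iq).
\end{equation*}
As $\sigma$ is real, $B(b_1+b_2)=0$. By \eqref{eq:key}, $q=0$ and all $j(p)=0$. Hence $\sigma=0$.
\end{proof}

\begin{lemma}\label{lem:local}
In the $\ell^2$ topology, $\cC$ is a smooth Hilbert manifold, and $u$ is a local diffeomorphism to $\cT$ with its Weil--Petersson structure. The norm of $(du_s)^{-1}$ is bounded in terms of $d$ and $\|s\|_\infty$.
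\end{lemma}

\begin{proof}
For small $\sigma\in\ell^2(E;\mathbb{R})$, put $\Psi(\sigma)=(\log h_p(s+\sigma))\in\mathfrak{b}$, computing each $h_p$ with one face at $p$ held fixed. Let $\mu(\sigma)$ be the Beltrami coefficient on $S$ given by
\eqref{eq:mu} for the circle maps which compare $s$ with $s+\sigma$. Each coordinate of $\Psi$, and the restriction of $\mu$ to each disk, is a smooth function of boundedly many coordinates of $\sigma$. These functions vanish at $0$,
and their derivatives of each order are uniformly bounded. So $\Psi$ is smooth, and $\mu$ is smooth with values in $L^\infty\cap L^2$.

Near $s$, the space $\cC$ is $\Psi^{-1}(0)$, and $u$ is $\beta\circ\mu$ in the Bers chart at $S$. By Lemma \ref{lem:A} and \eqref{eq:KS}, $d\Psi_0$ is surjective, and $d(\beta\circ\mu)_0$ is an isomorphism on $\ker d\Psi_0$ with inverse
of norm at most $C$. The implicit function theorem completes the proof.
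\end{proof}

\section{Proof of Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) is Proposition \ref{prop:bound}.

We next show that $u$ lifts paths. Let $X(t)$, $0\le t\le1$, be a $C^1$ path in the Hilbert manifold $\cT$, and suppose that $u(s(0))=X(0)$. By Lemma \ref{lem:local}, the path has a unique lift $s(t)$ on some interval $[0,t_0)$. The path
is bounded in the Teichm\"uller metric, so Proposition \ref{prop:bound} bounds $\|s(t)\|_\infty$ independently of $t$. By Lemma \ref{lem:local} again, the lift has bounded speed in $\ell^2$, and it converges as $t\to t_0$. The limit is
bounded and satisfies \eqref{eq:closing}, so it lies in $\cC$. The lift therefore continues to all of $[0,1]$.

To prove (1), let $\mu$ be a Beltrami coefficient on $X_0$ with $\|\mu\|_\infty<1$. Take an exhaustion of $X_0$ by compact sets, and let $\mu_n$ equal $\mu$ on the $n$th set and zero elsewhere. The path $t\mapsto[t\mu_n]$ is smooth in the
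Hilbert manifold $\cT$. Lifting it from the Koebe packing gives $s_n\in\cC$ with $u(s_n)=[\mu_n]$. By Proposition \ref{prop:bound}, the $s_n$ are uniformly bounded. So a subsequence converges on each edge to some $s\in\cC$.

By \eqref{eq:mu}, the Beltrami coefficients of $F_{s_n}$ converge almost everywhere to that of $F_s$, and their sup norms stay away from $1$. Hence the normalized lifts of $F_{s_n}$ converge uniformly on $\overline{\D}$ to that of $F_s$. In
the same way, the normalized solutions of the Beltrami equations for $\mu_n$ converge to the solution for $\mu$. The two sequences have the same boundary values, so $u(s)=[\mu]$.

Finally, $u$ is a surjective local diffeomorphism which lifts $C^1$ paths. Lifting the radial segments of a ball in a chart shows that the ball is evenly covered, so $u$ is a covering. If $\Sigma$ is a disk or is closed, the components of $\cT$
are simply connected. This proves (3).
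\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schoen}]
By the Beurling--Ahlfors theorem, the given homeomorphism has a $K$-quasiconformal extension, with $K$ depending only on its quasisymmetry constant. By Theorem \ref{thm:main}, its class is $u(s)$ for some $s\in\cC$ with
$\|s\|_\infty\le C(d,K)$. Identify $S_s$ conformally with $\D$ so that $F=F_s$ has the given boundary values, and let $\delta$ be the developing map. The bounds follow from Lemma \ref{lem:geometry}.
\end{proof}

\end{document}
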